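\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{conv}[equation]{Conventions}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\z}{\mathbb{Z}}
\newcommand{\Vir}{{\rm Vir}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title{A growth gap for modules over the Virasoro algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The enveloping algebra of the Virasoro algebra grows like $e^{\sqrt n}$, as does the partition function. We prove that a finitely generated Virasoro module either grows at this maximal rate or has polynomial growth; no intermediate rate occurs. The lower bound in the first case is uniform over all modules, and the second case can be recognized from a single value of the growth function. Modules of nonzero central charge always belong to the first case, which gives a Bernstein inequality for the Virasoro algebra. We obtain the same dichotomy for the positive Witt algebra and for all polynomial subalgebras.
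\end{abstract}


\maketitle

\section{Introduction}
All vector spaces are over $\cc$, and $\z_{\ge n}$ is the set of integers that are at least $n$.

The Virasoro algebra $\Vir$ has a basis $\{z, e_j \mid j \in \z\}$, where $z$ is central and
$$
[e_j, e_k] = (k-j)e_{j+k} + \delta_{k,-j} \frac{j^3-j}{12} z .
$$
Its quotient by $\cc z$ is the Witt algebra, which we identify with $\cc[t^{\pm}]$ by $e_j \mapsto t^j$. We write $\Vir^{\pm}$ for the span of the $e_{\pm j}$ with $j \ge 1$. For a nonzero polynomial $f$, the \emph{polynomial subalgebra} $\Vir^f$ is the preimage in $\Vir$ of $f\,\cc[t^\pm]$.

The familiar simple $\Vir$-modules come in two sizes. The small ones include the intermediate series modules (see \cite{M92}), the modules $\Omega(\lambda,b)$ of L\"u and Zhao \cite{LZ14}, and the modules that Ondrus and Wiesner \cite{OW18} induced from characters of $\Vir^f$. Pham \cite{P25} later placed the last family within the orbit method. All of these have polynomial growth and central charge zero.

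The large ones include the nontrivial highest weight modules \cite{FF90}, the modules of Mazorchuk and Zhao \cite{MZ14}, and their tensor products with small modules \cite{OW18}. These grow like $e^{\sqrt n}$, which is also the growth of $U(\Vir)$ itself. A classification of all simple modules is not expected, but one can ask whether this division into two sizes is an accident of the known constructions. Over a finite-dimensional Lie algebra, growth is controlled by a Hilbert polynomial. Nothing of the kind is available here, and $U(\Vir)$ is not even noetherian \cite{SW14}.

Much more is known about two-sided ideals. Iyudu and Sierra \cite{IS20} showed that every proper quotient algebra of $U(\Vir)/(z-c)$ has polynomial growth. Recently Pham and Tan \cite{PT26} proved the conjecture of \cite{PS23} that $U(\Vir)/(z-c)$ is simple for $c \neq 0$. Petukhov \cite{Pe26} showed that every nonzero ideal of the enveloping algebra of the Witt algebra contains the values of a standard polynomial. These theorems give no lower bound on the growth of a faithful module.

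In this paper we show that the two sizes are the only ones, with no assumption on weights, central charge or simplicity. Let $U_n$ be the $n$th term of the filtration of $U(\Vir)$ in which $e_j$ has degree $\max(|j|,1)$ and $z$ has degree $1$. We prove that for every nonzero vector $v$ in every $\Vir$-module,
$$
\text{either $\dim U_nv$ is bounded by a polynomial in $n$,}
$$
$$
\text{or}\quad \dim U_n v \ge 2^{\sqrt n/4096\,-1} \quad \text{for all } n \ge 0 .
$$
The first alternative forces a power of $z$ to annihilate $v$. Thus a nonzero central charge imposes maximal growth, in the way that Bernstein's inequality \cite{B72} bounds the size of modules over a Weyl algebra. The exponent $\frac12$ in $\sqrt n = n^{1/2}$ is best possible; we have not tried to optimize the constant $4096$. The statement has the same form as Grigorchuk's gap conjecture for groups \cite{G14}. As in the theorem of Shalom and Tao \cite{ST10}, slow growth at one scale is enough to imply polynomial growth.

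We encode elements of $U(\Vir)$ by Laurent polynomials in several variables and exploit divisibility by Vandermonde determinants. This calculus is taken from Feigin, Kanel-Belov and Khoroshkin \cite{FKK} and from \cite{Pe26}, and in two variables it appears in the differentiators of Billig and Futorny \cite{BF16}. We indicate specific debts where they arise. The main difficulty is that slow growth at one scale provides only finitely many relations, and these need not imply the corresponding relations of higher degree. We show that each relation that fails produces a vector satisfying relations in one variable fewer, and this allows an induction.

The paper is arranged as follows. Section \ref{sec:calculus} fixes the notation for growth and sets up the calculus of polynomials. In Section \ref{sec:relations} we extract relations from slow growth and treat the central charge. In Section \ref{sec:range} we extend these relations to a much larger, though still finite, range of degrees. Section \ref{sec:layers} contains the induction on the number of variables. The main result is Theorem \ref{thm:main} of Section \ref{sec:main}, and Section \ref{sec:applications} applies it to polynomial subalgebras and to left ideals. Beyond the PBW theorem and the classical estimate for the partition function, the proof of the main result uses nothing from the literature.

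\section{Polynomials and the enveloping algebra}\label{sec:calculus}

Here we define the growth of a module, and we translate commutation in the enveloping algebra into operations on polynomials.

\subsection{Growth}
Put $U = U(\Vir)$ and $U^+ = U(\Vir^+)$. Give $e_j$ degree $|j|$ for $j \neq 0$, and give $e_0$ and $z$ degree $1$. Let $U_n$ be the span of the products of these elements of total degree at most $n$. Define $U^+_n$ in the same way, using only the $e_j$ with $j \ge 1$. Brackets do not raise the total degree, so the ordered monomials of degree at most $n$ form a basis of $U_n$. If $\pi$ is the partition function, then for some constant $C$ and all $n \ge 1$,
\begin{equation}\label{eqn:upper}
\dim U_n \le (n+1)^2 \Big( \sum_{j \le n} \pi(j) \Big)^2 \le e^{C\sqrt n}.
\end{equation}

Suppose that a module $M$ is generated by a finite-dimensional subspace $V$. Its \emph{growth} is the function $n \mapsto \dim U_nV$, taken up to the usual equivalence: two functions $g$ and $h$ are equivalent if $g(n) \le Ch(Cn)$ and $h(n) \le Cg(Cn)$ for some $C$. The span $S$ of $1, z, e_0, e_{\pm1}, e_{\pm2}$ satisfies $U_n \subseteq S^n \subseteq U_{2n}$. Hence this is the standard notion of growth, and polynomial growth means finite Gelfand--Kirillov dimension.

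\subsection{Operators attached to polynomials}
For an ordered list of variables, define a linear map $\Psi$ from Laurent polynomials to $U$ by
$$
\Psi(t_1^{j_1} \cdots t_k^{j_k};\, t_1, \ldots, t_k) = e_{j_1} \cdots e_{j_k}.
$$
The list prescribes the order of the factors, and we omit it when it is clear.

\begin{conv}\label{conv}
We call $F$ \emph{positive} if it is a polynomial divisible by each variable in the list; then $\Psi(F) \in U^+$. For $\mathbf t = (t_1, \ldots, t_k)$, set
$$
\Delta(\mathbf t) = \prod_{i<j}(t_i - t_j), \qquad
\Gamma(\mathbf t) = t_1 \cdots t_k\, \Delta(\mathbf t), \qquad
\Theta(\mathbf t) = \Gamma(\mathbf t)^{20}.
$$
Thus $\Theta$ is symmetric, and it has degree $20k$ in each variable and total degree $10k(k+1)$. For a set $S$ of indices, $\mathbf t_S$ is the corresponding sublist. For pairs of variables $(x_1,y_1), \ldots, (x_k,y_k)$, set
$$
\Pi = \prod_{i<j} (x_i - x_j)(x_i-y_j)(y_i-x_j)(y_i-y_j).
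$$
We write $\delta_x = x\,\partial/\partial x$, and $\CT_x$ denotes the constant term in $x$. The symbol $\deg$ without a subscript denotes total degree.
\end{conv}

To \emph{expand} $F(\mathbf x, \mathbf t)$ in $\mathbf x$ is to write $F = \sum_a \mathbf x^a F_a(\mathbf t)$, so that $\Psi(F; \mathbf x, \mathbf t) = \sum_a \Psi(\mathbf x^a)\Psi(F_a)$. Any polynomial in $\mathbf t$ that divides $F$ also divides every $F_a$.

The bracket of $\Vir$ gives the following formula, as one checks on monomials:
\begin{align}\label{eqn:swap}
\Psi(F; \mathbf a, x, y, \mathbf b) - \Psi(F; \mathbf a, y, x, \mathbf b)
&= \Psi\big( (\delta_y - \delta_x)F|_{y=x};\, \mathbf a, x, \mathbf b\big) \\
&\quad + \frac{z}{12}\, \Psi\big( \CT_x ( (\delta_x^3 - \delta_x)F|_{y=x});\, \mathbf a, \mathbf b \big). \nonumber
\end{align}
The last term vanishes when $F$ is positive. This proves the next lemma (compare \cite[Lemma 2.1]{Pe26}), which we use without comment whenever we reorder a list.

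\begin{lem}\label{lem:commute}
Adjacent variables $x$ and $y$ may be interchanged in the list without changing $\Psi(F)$, provided that $(x-y)^4$ divides $F$, or that $F$ is positive and $(x-y)^2$ divides $F$.
\end{lem}

For a Laurent polynomial $H$ in pairs of variables $(x_1,y_1), \ldots, (x_k,y_k)$, define
\begin{equation}\label{eqn:alt}
\Phi(H) = \sum_{S \subseteq \{1, \ldots, k\}} (-1)^{|S|}\, \Psi(H; \mathbf l_S),
\end{equation}
where $\mathbf l_S$ is the list $(x_1,y_1, \ldots, x_k,y_k)$ with $x_i$ and $y_i$ interchanged for each $i \in S$. Then $\Phi(\prod_i x_i^{a_i}y_i^{b_i}) = [e_{a_1},e_{b_1}] \cdots [e_{a_k},e_{b_k}]$. So $\Phi(H)$ is computed by applying the right side of (\ref{eqn:swap}) to each pair.

\begin{lem}\label{lem:pass}
Let $H$ be a positive polynomial in the list $(\mathbf u, s, \mathbf b)$, where $s$ is a single variable. Then
$$
\Psi(H; \mathbf u, s, \mathbf b) = \Psi(H; s, \mathbf u, \mathbf b) + \Psi(H^\sharp; \mathbf u, \mathbf b),
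\qquad H^\sharp = \sum_i (\delta_s - \delta_{u_i})H|_{s = u_i}.
$$
If $\Theta(\mathbf u)$ divides $H$, then it divides $H^\sharp$.
\end{lem}
\begin{proof}
The formula follows by repeated use of (\ref{eqn:swap}). For the last claim we may take $H = s^a \Theta(\mathbf u) h(\mathbf u, \mathbf b)$, so that $H^\sharp = \sum_i u_i^a(a - \delta_{u_i})(\Theta h)$. It is now enough to observe that
$$
\frac{1}{\Theta}\sum_i u_i^a\, \delta_{u_i}\Theta = 20 \Big( \sum_i u_i^a + \sum_{i<j} \frac{u_i^{a+1} - u_j^{a+1}}{u_i - u_j} \Big)
$$
is a polynomial.
\end{proof}

\begin{lem}\label{lem:division}
Let $p, k \ge 1$, and let $h \in \cc[t_1, \ldots, t_m]$ be homogeneous. Then
$$
h = \sum_{|S| = k} h_S\, \Gamma(\mathbf t_S)^p + h_0,
$$
where all summands are homogeneous of degree $\deg h$, and each monomial of $h_0$ has at most $k-1$ exponents that are $\ge pk$.
\end{lem}
\begin{proof}
If $S = \{i_1 < \cdots < i_k\}$, the lexicographic leading monomial of $\Gamma(\mathbf t_S)^p$ is $t_{i_1}^{pk} t_{i_2}^{p(k-1)} \cdots t_{i_k}^p$. It divides every monomial whose exponents at $S$ are all $\ge pk$. Now apply the division algorithm.
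\end{proof}

\section{Relations forced by slow growth}\label{sec:relations}

A dimension count, of the kind used in Joseph's proof of Bernstein's inequality, produces one relation in a module of slow growth. In this section we turn that relation into a standard family of relations. For a relation in $r$ variables, it is essential that the cost in degree be only $O(r^2)$.

The following lemma is a version of the construction in \cite[Proposition 4.4]{FKK}; see also \cite[Lemma 5.2]{Pe26}. The exponent of $\Pi$ used there grows with $r$, and we need it to be constant. We write $\ad : U^+ \to {\rm End}(U^+)$ for the algebra homomorphism extending the adjoint action.

\begin{lem}\label{lem:mult}
Let $F$ be a positive polynomial in $\mathbf t = (t_1, \ldots, t_r)$, let $\beta \in \z_{\ge 0}^r$, and put
$$
G = \Pi^4 \prod_{i=1}^r (x_i - y_i)^2 x_i^{\beta_i+1} y_i ,
$$
with the list $(x_1,y_1, \ldots, x_r,y_r)$. Then $\deg G \le |\beta| + 8r^2$, and
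$$
\ad(\Psi(G))\, \Psi(F) = (-4)^r\, \Psi\Big( \Delta(\mathbf t)^{16} (t_1 \cdots t_r)^4 F \sum_{\sigma \in S_r} \mathbf t^{\sigma\beta} \Big).
$$
\end{lem}
\begin{proof}
The degree of $G$ is $|\beta| + 8r(r-1) + 4r$. By the Leibniz rule, the left side is a sum over the maps $\varphi$ from the $2r$ variables of $G$ to $\{1, \ldots, r\}$. The map records the factor of $\Psi(F)$ on which each variable acts.

A nested commutator $[e_{a_1},[\ldots,[e_{a_q},e_b]\ldots]]$ with positive indices equals $e_{a_1 + \cdots + a_q + b}$ times a polynomial of degree $q$ in the indices. So the term for $\varphi$ is obtained from $GF$ as follows. For each $i$, apply a differential operator of order $q = |\varphi^{-1}(i)|$ in $t_i$ and the variables of $\varphi^{-1}(i)$, and then set these variables equal to $t_i$.

Suppose that a fibre of size $q$ meets two different pairs $\{x_j,y_j\}$. At least $q-1$ factors of $\Pi$ vanish when the variables of this fibre are set equal. Hence $G$ vanishes there to order at least $4(q-1) > q$, and the term is zero. In the remaining terms each fibre lies within one pair. There are $r$ fibres and $r$ pairs, so the fibres are exactly the pairs.

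For such a fibre, both derivatives must fall on $(x_j-y_j)^2$. We have
$$
[e_a,[e_b,e_c]] = (c-b)(b+c-a)e_{a+b+c},
$$
and the part of the coefficient that is quadratic in $a,b$ is $ab - b^2$. Finally, $(\delta_x\delta_y - \delta_y^2)(x-y)^2$ takes the value $-4t^2$ at $x=y=t$. Summing over the bijections between pairs and factors gives the formula.
\end{proof}

Nagpal and Snowden \cite{NS20} showed that a nonzero ideal of $\cc[t_1,t_2,\ldots]$ that is stable under permutations contains a Vandermonde determinant, and this fact is applied to the Witt algebra in \cite{Pe26}. In the next proof, a Laplace expansion does the same job using only $2r$ variables.

\begin{prop}\label{prop:relations}
Let $\cU$ be $U$ or $U^+$, and let $v$ be a vector in a $\cU$-module. Suppose that $r \ge 1$, that $n \ge 12r^2$, and that $\dim \cU_{3n}v < 2^{r/2}$. Then
$$
\Psi(F)\, \cU_n v = 0 \quad \text{for all } F \in \Theta\,\cc[t_1, \ldots, t_{2r}] \text{ with } \deg F \le n.
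$$
\end{prop}
\begin{proof}
For each $r$-element subset $I$ of $\{1, \ldots, 2r\}$, let $a_I = \det(t_j^i)_{i \in I,\, 1 \le j \le r}$. These alternating polynomials span a space of dimension $\binom{2r}{r} \ge 2^r$. For $f$ in this space, $\Psi(\Delta^3 f)$ lies in $U^+_{4r^2}$, and so it maps $\cU_{3n-4r^2}v$ into $\cU_{3n}v$. The space of linear maps between these two spaces has dimension less than $2^r$. Hence there is $f = \sum_I c_Ia_I \neq 0$ with
$$
\Psi(\Delta^3 f)\, \cU_{3n-4r^2}v = 0.
$$

Apply Lemma \ref{lem:mult} to $\Delta^3f$, with $|\beta| \le n$. The result is a sum of elements $u'\Psi(\Delta^3f)u''$ with $u'' \in U^+_{n+8r^2}$. It therefore annihilates $\cU_{2n-12r^2}v$, which contains $\cU_nv$. The polynomial $\Delta^{19}f$ is symmetric and divisible by $\Delta^2$. By Lemma \ref{lem:commute}, all $r!$ terms of the sum in Lemma \ref{lem:mult} have the same image under $\Psi$. Thus
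\begin{equation}\label{eqn:idealrel}
\Psi\big( \Delta^{19} (t_1 \cdots t_r)^4 f g \big)\, \cU_nv = 0 \quad \text{for all } g \in \cc[t_1, \ldots, t_r] \text{ with } \deg g \le n.
\end{equation}

Choose $I$ with $c_I \neq 0$, and let $I'$ be its complement. Now let $\mathbf t = (t_1, \ldots, t_{2r})$. Laplace expansion gives
$$
c_I\, \Gamma(\mathbf t) = \sum_{|S| = r} \pm f(\mathbf t_S)\, a_{I'}(\mathbf t_{S'}),
$$
where $S'$ is the complement of $S$. Indeed, the part $c_Ja_J$ of $f$ with $J \neq I$ contributes a determinant with a repeated row.

Write $F = \Gamma^{20}h$. Then $F$ is a linear combination of the polynomials $\Gamma^{19}h\, f(\mathbf t_S)a_{I'}(\mathbf t_{S'})$. In each of them, move the variables $\mathbf t_S$ to the end of the list and expand in $\mathbf t_{S'}$. Every coefficient has the form in (\ref{eqn:idealrel}), and the result follows.
\end{proof}

These relations already restrict the central charge. Vandermonde determinants and standard polynomials are used to detect the central element in \cite{FKK} and \cite{PT26}, following ideas of Etingof. What we need is a bound on the degrees involved.

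\begin{prop}\label{prop:central}
Let $v$ be a vector in a $\Vir$-module. If $\dim U_{576r^2}v < 2^{r/2}$ for some $r \ge 1$, then $z^{2r}v = 0$.
\end{prop}
\begin{proof}
Put $m = 2r$ and $n = 192r^2$, so that Proposition \ref{prop:relations} applies. In the pairs of variables $(s_1,t_1), \ldots, (s_m,t_m)$, define
$$
H_0 = \Theta(\mathbf t) \prod_i (t_i - s_i)^3 \prod_{i<j} \big( (s_i-s_j)(s_i-t_j)(t_i-s_j) \big)^4 .
$$
This is homogeneous of degree $D = 16m^2+7m \le 20m^2$. Choose a monomial $\mathbf t^\eta$ that has a nonzero coefficient $\kappa$ in $(t_1 \cdots t_m)^3\Delta(\mathbf t)^{12}\Theta(\mathbf t)$. Then $|\eta| = D$. Let $H = H_0\,\mathbf s^{-\eta}$.

We compute $\Phi(H)$ from (\ref{eqn:swap}). Since $(t_i-s_i)^3$ divides $H$, only the central term survives for each pair, and all three derivatives must fall on this factor. The value of $\delta_s^3(t-s)^3$ at $s=t$ is $-6t^3$. Hence
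$$
\Phi(H) = \kappa\,(-z/2)^m .
$$

Now consider one summand of (\ref{eqn:alt}). Any two variables with different indices may be interchanged. So we can move each $s_i$ to the beginning of the list if it precedes $t_i$, and to the end otherwise. Expanding in $\mathbf s$ gives a linear combination of elements $u'\Psi(F)u''$. Here $F$ is a polynomial multiple of $\Theta(\mathbf t)$ with $\deg F \le D \le n$, and $u''$ is a monomial of degree at most $2D+m \le 41m^2 \le n$. Each of these elements annihilates $v$ by Proposition \ref{prop:relations}. Therefore $z^mv = 0$.
\end{proof}

\section{Enlarging the range of the relations}\label{sec:range}

Proposition \ref{prop:relations} gives relations in $k = 2r$ variables up to a degree proportional to $k^2$. The induction in Section \ref{sec:layers} requires degrees of order $k^4$. We close this gap by increasing the number of variables.

Throughout the section, $v$ is a vector in a $\Vir^+$-module. We say that $v$ \emph{satisfies $\cR(k,p,n)$} if $\Psi(F)v = 0$ for all $F \in \Gamma^p\,\cc[t_1, \ldots, t_k]$ with $\deg F \le n$. For $k=2$, the next lemma is akin to the quadratic identity for differentiators in \cite{BF16}.

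\begin{lem}\label{lem:double}
Let $p \ge 2$. If $v$ satisfies $\cR(k,p,n)$, then $v$ satisfies $\cR(k,4p,2n-2pk^2)$.
\end{lem}
\begin{proof}
It is enough to consider $F = \Delta^{4p}\mathbf t^\eta$, where all $\eta_i \ge 4p$ and $\deg F \le 2n - 2pk^2$. Choose $\beta_i, \gamma_i \ge 0$ with $\beta_i + \gamma_i = \eta_i - 2p - 1$ and $|\beta_i - \gamma_i| \le 1$. Put
$$
H = \Pi^p \prod_{i=1}^k (y_i - x_i)\, x_i^{p+\beta_i} y_i^{p+\gamma_i}.
$$
In computing $\Phi(H)$, each operator $\delta_{y_i} - \delta_{x_i}$ must fall on $y_i - x_i$. Hence $\Phi(H) = 2^k\Psi(F)$.

In a summand of (\ref{eqn:alt}), move the first variable of every pair to the beginning of the list, and expand in these $k$ variables. Each coefficient is a multiple of $\Gamma^p$ in the other $k$ variables. Its degree is at most
\begin{align*}
2pk(k-1) + k + pk + \sum_i \max(\beta_i,\gamma_i) &\le 2pk(k-1) + k + \tfrac12|\eta| \\
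&\le \tfrac12 \deg F + pk^2 \le n .
\end{align*}
So every summand annihilates $v$.
\end{proof}

\begin{lem}\label{lem:enlarge}
If $v$ satisfies $\cR(k,20,n)$ and $n \ge 2^{18}k^2$, then $v$ satisfies $\cR(2k,20,32n)$.
\end{lem}
\begin{proof}
Let $T = 20 \cdot 4^6$. Six applications of Lemma \ref{lem:double} show that $v$ satisfies $\cR(k,T,64(n-1260k^2))$. In particular, $v$ satisfies $\cR(k,T,32n)$.

Let $F = \Theta h$ be a homogeneous polynomial in $2k$ variables with $\deg F \le 32n$. Decompose $h$ as in Lemma \ref{lem:division}, with $p = T$. Because of the factor $\Theta$, we may order the variables as we please in each resulting term.

For a term $\Theta h_S\Gamma(\mathbf t_S)^T$, put $\mathbf t_S$ last and expand in the other variables. The result annihilates $v$ by $\cR(k,T,32n)$.

Each monomial of $h_0$ has $k$ variables whose exponents are less than $Tk$. Multiply this monomial by $\Theta$, put those $k$ variables last, and expand in the others. Each coefficient is divisible by $\Gamma^{20}$ in the last $k$ variables, and its degree is at most $k(Tk + 40k) \le n$. The result annihilates $v$ by $\cR(k,20,n)$.
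\end{proof}

\begin{cor}\label{cor:window}
If $v$ satisfies $\cR(k_0,20,2^{18}k_0^2)$, then there is $k$ with $1 \le k \le 2k_0^3$ such that $v$ satisfies $\cR(k,20,60k^4)$.
\end{cor}
\begin{proof}
Lemma \ref{lem:enlarge} can be iterated, since $32 \ge 4$. After $j$ steps we obtain $\cR(k,20,n)$ with $k = 2^jk_0$ and $n = 32^j\,2^{18}k_0^2$. Thus $n/k^4 = 2^{j+18}/k_0^2$. Take the least $j$ with $2^j \ge k_0^2$.
\end{proof}

\section{Modules satisfying finitely many relations}\label{sec:layers}

We now show that finitely many of the relations $\Psi(\Theta\,\mathbf t^\alpha)v = 0$ force polynomial growth.

\begin{conv}\label{conv2}
In this section $M$ is a graded $\Vir^+$-module generated by a vector $v$ of degree $0$, where $e_j$ raises degrees by $j$. Fix $k \ge 1$. For $\alpha \in \z_{\ge0}^k$, put
$$
w_\alpha = \Psi\big(\Theta(t_1, \ldots, t_k)\,\mathbf t^\alpha\big)\, v .
$$
This vector is homogeneous of degree at least $|\alpha|$. By Lemma \ref{lem:commute}, it is unchanged when the entries of $\alpha$ are permuted.

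Write $\beta \prec \alpha$ if the decreasing rearrangement of $\beta$ is lexicographically smaller than that of $\alpha$. Every $\alpha$ has only finitely many predecessors. Put $M_\alpha = \sum_{\beta \prec \alpha} U^+w_\beta$. We say that $v$ is \emph{$(k,N)$-bounded} if $w_\alpha = 0$ whenever all entries of $\alpha$ are at most $N$.
\end{conv}

We first treat the case in which all of the relations hold.

\begin{lem}\label{lem:exact}
If $w_\alpha = 0$ for all $\alpha \in \z_{\ge 0}^k$, then $\dim U^+_nv \le (n+1)^{21k}$ for all $n$.
\end{lem}
\begin{proof}
We claim that $U^+_nv$ is spanned by the vectors $e_{j_1} \cdots e_{j_d}v$ with $j_1 \le \cdots \le j_d$ and $\sum_i j_i \le n$ in which at most $k-1$ indices exceed $20k$. There are at most $(n+1)^{20k}(n+1)^{k-1}$ of these.

We argue by induction on the length $d$ of a product $\Psi(t_1 \cdots t_d\, h)$, where $h$ is a monomial. Reordering the list changes $\Psi$ by shorter products of the same degree. Decompose $h$ as in Lemma \ref{lem:division}, with $p=20$. Each term $t_1 \cdots t_d\, h_S\Theta(\mathbf t_S)$ gives an operator annihilating $v$ once $\mathbf t_S$ is put last. The monomials of $t_1 \cdots t_d\, h_0$ give products of the required form after reordering.
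\end{proof}

In general the vectors $w_\alpha$ with large $\alpha$ need not vanish. The next two lemmas describe $w_\alpha$ modulo its predecessors. The first shows that $w_\alpha$ is redundant when $\alpha$ has only one large entry.

\begin{lem}\label{lem:onelarge}
Suppose that $\alpha_1 > 40k^2$ and that $\alpha_i < 20k$ for all $i \ge 2$. Then $w_\alpha \in M_\alpha$.
\end{lem}
\begin{proof}
Let $\mathbf s = (t_2, \ldots, t_k)$ and $\alpha' = (\alpha_2, \ldots, \alpha_k)$. Put
$$
g(x) = x^{20}\prod_{i \ge 2}(x - t_i)^{20},
$$
so that $\Theta(x, \mathbf s) = g(x)\Theta(\mathbf s)$. The polynomial $g$ is monic of degree $20k$ in $x$, and it has degree $20$ in each $t_i$. With $a = \alpha_1 - 20k - 1$, define
$$
H = (y-x)\,x^a g(x)g(y)\,\Theta(\mathbf s)\,\mathbf s^{\alpha'} .
$$

Expand $H$ in $x$. Each coefficient is $\Theta(y, \mathbf s)$ times a polynomial of degree at most $1$ in $y$ and at most $\alpha_i + 20$ in $t_i$. All of these bounds are less than $\alpha_1$, so $\Psi(H; x,y,\mathbf s)v \in M_\alpha$. Since $a+1 < \alpha_1$, expanding in $y$ shows in the same way that $\Psi(H; y,x,\mathbf s)v \in M_\alpha$. By (\ref{eqn:swap}), the difference of these two vectors is
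$$
2\,\Psi\big( \Theta(x, \mathbf s)\, x^{a+1}g(x)\,\mathbf s^{\alpha'} \big)\, v .
$$
The polynomial $x^{a+1}g(x)\mathbf s^{\alpha'}$ is $x^{\alpha_1}\mathbf s^{\alpha'}$ plus monomials in which every exponent is less than $\alpha_1$. Hence $2w_\alpha \in M_\alpha$.
\end{proof}

When $\alpha$ has at least two large entries, $w_\alpha$ satisfies relations in $k-1$ variables modulo its predecessors. The point is that one large variable of $w_\alpha$ can serve as the missing $k$th variable.

\begin{lem}\label{lem:twolarge}
Suppose that $k \ge 2$, that $\alpha_1 \ge \cdots \ge \alpha_k$, and that $\alpha_2 \ge 20k$. Let $\mathbf x = (x_1, \ldots, x_{k-1})$, and let $\gamma \in \z_{\ge0}^{k-1}$ satisfy $\gamma_j + 40k^2 < \alpha_1$ for all $j$. Then
$$
\Psi\big(\Theta(\mathbf x)\,\mathbf x^\gamma\big)\, w_\alpha \in M_\alpha .
$$
\end{lem}
\begin{proof}
Let $\ell \ge 2$ be the largest index with $\alpha_\ell \ge 20k$. Define
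$$
Q = \prod_{i=1}^{\ell} \prod_{j=1}^{k-1} \Big(1 - \frac{x_j}{t_i}\Big)^{20},
\qquad
H = \Theta(\mathbf x)\,\mathbf x^\gamma\, \Theta(\mathbf t)\, \mathbf t^\alpha\, Q .
$$
By the choice of $\ell$, the product $\mathbf t^\alpha Q$ is a polynomial. Each term of $Q$ other than $1$ lowers some exponent of $\mathbf t^\alpha$ and raises none. Therefore
$$
\Psi(H; \mathbf x, \mathbf t)\,v \equiv \Psi\big(\Theta(\mathbf x)\,\mathbf x^\gamma\big)\,w_\alpha \pmod{M_\alpha}.
$$
It remains to show that $\Psi(H; \mathbf x, \mathbf t)v \in M_\alpha$.

The factor $Q$ allows us to move $t_1, \ldots, t_{\ell-1}$ to the beginning of the list. Do this, and expand in these variables. Write $y = t_\ell$. We are left with positive polynomials $H'$ in the list $(\mathbf x, y, t_{\ell+1}, \ldots, t_k)$ having the following properties:
\begin{itemize}
\item[(a)] $H'$ is divisible by $\Theta(\mathbf x, y)$, and by $(y - t_i)^2$ for each $t_i$ that follows $y$ in the list;
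\item[(b)] $\deg_y H' \le \alpha_\ell + 20k$;
\item[(c)] $\deg_{t_i}H' < 40k$ for each $t_i$ that follows $y$ in the list;
\item[(d)] $\deg_{x_j}H' \le \gamma_j + 40k$ for each $j$.
\end{itemize}

We remove the variables $t_{\ell+1}, \ldots, t_k$ one at a time. Let $s$ be the first of them, and apply Lemma \ref{lem:pass} with $\mathbf u = (\mathbf x, y)$. In the term where $s$ comes first, expand in $s$; the coefficients again satisfy (a)--(d).

The other term is given by $(H')^\sharp$, which is divisible by $\Theta(\mathbf x, y)$. The summand of $(H')^\sharp$ with $u_i = y$ is zero, because $(y-s)^2$ divides $H'$. The remaining summands involve only differentiation in $s$ and $x_j$, followed by the substitution $s = x_j$. So $(H')^\sharp$ is positive and satisfies (a)--(c), and the bound in (d) increases by at most $40k$.

After $k - \ell \le k-2$ such steps, $\Psi(H; \mathbf x, \mathbf t)v$ is expressed as a sum of $U^+$-multiples of vectors $\Psi(\Theta(\mathbf x,y)\,h)v$, where
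$$
\deg_y h \le \alpha_\ell
\qquad \text{and} \qquad
\deg_{x_j} h \le \gamma_j + 40k^2 < \alpha_1 .
$$
Let $\beta$ be the exponent vector of a monomial of $h$. If $\alpha_\ell < \alpha_1$, then all entries of $\beta$ are less than $\alpha_1$. If $\alpha_\ell = \alpha_1$, then $\alpha_1 = \alpha_2$, whereas $\beta$ has no entry greater than $\alpha_1$ and at most one entry equal to $\alpha_1$. In both cases $\beta \prec \alpha$, as required.
\end{proof}

\begin{prop}\label{prop:layers}
If $v$ is $(k,40k^3)$-bounded, then $\dim U^+_nv \le (n+1)^{22k^2}$ for all $n \ge 0$.
\end{prop}
\begin{proof}
We use induction on $k$, for all graded cyclic modules at once. Let $K = \sum_\alpha U^+w_\alpha$. By Lemma \ref{lem:exact}, the part of $M/K$ in degrees at most $n$ has dimension at most $(n+1)^{21k}$.

The submodule $K$ is the union of the increasing sequence of graded submodules $M_\alpha$, indexed by the decreasing $k$-tuples $\alpha$. The successive quotients are the cyclic modules
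$$
L_\alpha = (M_\alpha + U^+w_\alpha)/M_\alpha .
$$
If $\alpha_1 \le 40k^3$, then $L_\alpha = 0$ by hypothesis. If $\alpha_1 > 40k^3$, and either $k=1$ or $\alpha_2 < 20k$, then $L_\alpha = 0$ by Lemma \ref{lem:onelarge}. In particular, this settles the case $k=1$.

For every other $\alpha$, Lemma \ref{lem:twolarge} shows that the generator of $L_\alpha$ is $(k-1,\, 40k^3 - 40k^2)$-bounded. Since $k^3 - k^2 \ge (k-1)^3$, the inductive hypothesis applies to $L_\alpha$ after a shift of the grading. So the part of $L_\alpha$ in degrees at most $n$ has dimension at most $(n+1)^{22(k-1)^2}$. This part is zero unless $|\alpha| \le n$, which leaves at most $(n+1)^k$ choices of $\alpha$. For $n \ge 1$ we conclude that
$$
\dim U^+_nv \le (n+1)^{21k} + (n+1)^{k + 22(k-1)^2} \le (n+1)^{22k^2}.
$$
The case $n=0$ is trivial.
\end{proof}

\section{The growth of Virasoro modules}\label{sec:main}

We now combine the preceding sections, first for $\Vir^+$ and then for $\Vir$.

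\begin{thm}\label{thm:positive}
Let $v$ be a vector in a $\Vir^+$-module. Suppose that $\dim U^+_{2^{22}r^2}v < 2^{r/2}$ for some integer $r \ge 1$. Then
$$
\dim U^+_nv \le (n+1)^{5632\,r^6} \quad \text{for all } n \ge 0 .
$$
\end{thm}
\begin{proof}
Replace the module by $\bigoplus_n U^+_nv/U^+_{n-1}v$. This does not change the numbers $\dim U^+_nv$, and it puts us in the setting of Conventions \ref{conv2}.

Proposition \ref{prop:relations}, with $n = 2^{20}r^2$, shows that $v$ satisfies $\cR(k_0,20,2^{18}k_0^2)$ for $k_0 = 2r$. By Corollary \ref{cor:window}, $v$ satisfies $\cR(k,20,60k^4)$ for some $k \le 16r^3$. If all entries of $\alpha \in \z_{\ge0}^k$ are at most $40k^3$, then
$$
\deg(\Theta\,\mathbf t^\alpha) \le 10k(k+1) + 40k^4 \le 60k^4 .
$$
Hence $v$ is $(k,40k^3)$-bounded. Now apply Proposition \ref{prop:layers}, and note that $22k^2 \le 5632\,r^6$.
\end{proof}

\begin{thm}\label{thm:main}
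Let $v$ be a nonzero vector in a $\Vir$-module. Then exactly one of the following holds.
\begin{itemize}
\item[(i)] There is $d$ such that $\dim U_nv \le (n+1)^d$ for all $n \ge 0$, and $v$ is annihilated by a power of $z$.
\item[(ii)] $\dim U_nv \ge 2^{\sqrt n/4096\,-1}$ for all $n \ge 0$.
\end{itemize}
More precisely, if
\begin{equation}\label{eqn:onescale}
\dim U_{2^{22}r^2}\,v < 2^{r/2}
\end{equation}
for a single integer $r \ge 1$, then {\rm (i)} holds with $d = 2^{14}r^6$, and $z^{2r}v = 0$.
\end{thm}
\begin{proof}
Clearly (i) and (ii) cannot both hold. Suppose first that (\ref{eqn:onescale}) fails for every $r \ge 1$. Given $n$, let $r = \lfloor \sqrt n/2^{11} \rfloor$. Then $\dim U_nv \ge 2^{r/2}$; for $r=0$ this holds because $v \neq 0$. This gives (ii).

Now suppose that (\ref{eqn:onescale}) holds for some $r$. Then $z^{2r}v = 0$ by Proposition \ref{prop:central}. Consider the graded module $\overline M = \bigoplus_n U_nv/U_{n-1}v$ over $\gr U$, with generator $\bar v$. In $\gr U$, the images of $\Vir^+$ and $\Vir^-$ satisfy their usual relations. They commute with each other, because $[e_j,e_{-k}] \in U_{j+k-1}$ for $j,k \ge 1$. Similarly, the images of $e_0$ and $z$ are central.

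The map $e_j \mapsto -e_{-j}$ is an isomorphism from $\Vir^+$ to $\Vir^-$ that preserves degrees. So Theorem \ref{thm:positive} applies to both of the graded modules $U(\Vir^\pm)\bar v \subseteq \overline M$. Choose homogeneous elements $u^\pm_i \in U(\Vir^\pm)$ such that the vectors $u^\pm_i\bar v$ form a basis of $U(\Vir^\pm)\bar v$. For each sign, at most $(n+1)^{5632r^6}$ of these elements have degree at most $n$.

Since the two subalgebras commute on $\overline M$, the vectors $e_0^{a}z^{b}u^+_iu^-_j\bar v$ span $\overline M$. Counting those of degree at most $n$, we obtain
$$
\dim U_nv \le (n+1)^{2 + 11264\,r^6} \le (n+1)^{2^{14}r^6}. \qedhere
$$
\end{proof}

\begin{cor}\label{cor:gap}
A finitely generated $\Vir$-module either has polynomial growth or has growth equivalent to $e^{\sqrt n}$. In the first case $z$ acts nilpotently. The same dichotomy of growth holds for finitely generated modules over the Witt algebra and over $\Vir^+$.
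\end{cor}
\begin{proof}
Apply Theorem \ref{thm:main} to each of finitely many nonzero generators. If all of them satisfy (i), then the module has polynomial growth and $z$ acts nilpotently. Otherwise, (ii) and (\ref{eqn:upper}) show that the growth is equivalent to $e^{\sqrt n}$. Modules over the Witt algebra are $\Vir$-modules on which $z$ acts as zero. For $\Vir^+$, argue in the same way from Theorem \ref{thm:positive}.
\end{proof}

For a nonzero central charge, Proposition \ref{prop:central} gives a better constant.

\begin{cor}\label{cor:bernstein}
Suppose that $z$ acts on a $\Vir$-module by a nonzero scalar. Then every nonzero vector $v$ satisfies $\dim U_nv \ge 2^{\sqrt n/48\,-1}$ for all $n \ge 0$.
\end{cor}
\begin{proof}
With $r = \lfloor \sqrt n/24 \rfloor$, Proposition \ref{prop:central} gives $\dim U_nv \ge 2^{r/2}$.
\end{proof}

\section{Polynomial subalgebras and left ideals}\label{sec:applications}

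In this last section we return to the modules of \cite{OW18}, and we record some finiteness properties of $U$ that follow from Theorem \ref{thm:main}.

\subsection{Polynomial subalgebras}
Let $f$ be a polynomial of degree $p$ with nonzero constant term, so that $\Vir^f$ has codimension $p$. The module induced from a character of $\Vir^f$ satisfies $\dim U_nv \le \binom{n+p}{p}$ at its canonical generator $v$, by the PBW theorem.

Next let $m \ge -1$, and induce from a character of the restricted polynomial subalgebra $\Vir^f \cap {\rm span}\{z, e_j \mid j \ge m\}$. The ordered monomials in $e_{-2}, e_{-3}, \ldots$ give linearly independent vectors when applied to the generator, so this module has growth $e^{\sqrt n}$. Both families contain simple modules \cite{OW18}. Thus both alternatives of Corollary \ref{cor:gap} occur among simple modules.

The dichotomy also holds for modules over $\Vir^f$ itself. The last assertion below extends the observation of \cite{OW18} that every character of $\Vir^f$ vanishes on $z$.

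\begin{cor}
Let $\mathfrak a \subseteq \Vir$ be a subalgebra of finite codimension $p$, and let $v$ be a nonzero vector in an $\mathfrak a$-module. Put $g(n) = \dim\, (U(\mathfrak a) \cap U_n)v$. Then either $g$ is bounded by a polynomial, or
$$
g(n) \ge (n+1)^{-p}\,2^{\sqrt n/4096\,-1} \quad \text{for all } n \ge 0 .
$$
If $z \in \mathfrak a$ and $g$ is bounded by a polynomial, then a power of $z$ annihilates $v$.
\end{cor}
\begin{proof}
Choose a basis of $\Vir$ that contains a basis of $\mathfrak a$ and a basis of each space $\Vir \cap U_n$. Order it so that the $p$ elements outside $\mathfrak a$ come first. The ordered monomials of total degree at most $n$ in this basis span $U_n$. Hence the vector $\tilde v = 1 \otimes v$ of the induced $\Vir$-module satisfies
$$
g(n) \le \dim U_n\tilde v \le (n+1)^p g(n).
$$
Now apply Theorem \ref{thm:main} to $\tilde v$.
\end{proof}

\subsection{Left ideals}
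The two statements below would be automatic if $U$ were noetherian. They survive because polynomial growth is detected at a single scale.

\begin{cor}
Let $I$ be a left ideal of $U$.
\begin{itemize}
\item[(i)] If $U/I$ has polynomial growth, then $I$ contains a finitely generated left ideal $J$ such that $U/J$ has polynomial growth.
\item[(ii)] If $U/I$ does not have polynomial growth, then it has a quotient of growth $e^{\sqrt n}$ all of whose proper quotients have polynomial growth.
\end{itemize}
\end{cor}
\begin{proof}
For (i), choose $r$ such that the generator of $U/I$ satisfies (\ref{eqn:onescale}). Let $J$ be the left ideal generated by the finite-dimensional space $I \cap U_{2^{22}r^2}$. The generator of $U/J$ also satisfies (\ref{eqn:onescale}), so Theorem \ref{thm:main} applies.

For (ii), consider the left ideals $I' \supseteq I$ for which $U/I'$ does not have polynomial growth. By (i), the union of a chain of such ideals is again of this kind. Zorn's lemma gives a maximal one, and Corollary \ref{cor:gap} gives the growth of the corresponding quotient.
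\end{proof}

Finally, Corollary \ref{cor:bernstein} can be regarded as a one-sided, quantitative form of the theorem of Pham and Tan \cite{PT26}. By \cite{IS20}, the quotient of $U/(z-c)$ by any nonzero two-sided ideal has polynomial growth. For $c \neq 0$, Corollary \ref{cor:bernstein} forces this quotient to be zero. This recovers the simplicity of $U/(z-c)$.

\end{document}
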